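# Continuous Symmetry Breaking in General Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the classical XY model on an arbitrary infinite weighted graph and ask when it is magnetised at low temperature. Recurrent graphs never are, by the Mermin–Wagner theorem, and the expected converse is that every graph of dimension greater than two is. We prove this converse. Our only assumption is that the effective resistance from a finite set to infinity is at most a negative power of the volume of the set. This holds whenever the heat kernel decays uniformly like $n^{-d/2}$, or a $d$-dimensional isoperimetric inequality holds, for some $d>2$. The threshold two is optimal, and no symmetry, growth bound or degree bound is needed. We further show that the magnetisation of a node $x$ at inverse temperature $\beta$ satisfies $1-m_x=\{1+O(\beta^{-1}\log\beta)\}R(x)/(2\beta)$, uniformly in $x$, where $R(x)$ is the effective resistance from $x$ to infinity. Finally, we show by example that a resistance bound holding only on average is not sufficient.

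## 1 INTRODUCTION

The XY model is the simplest ferromagnet with a continuous symmetry. On $\mathbb Z^d$ it has no spontaneous magnetisation when $d\le2$ (Mermin and Wagner, 1966), and it is magnetised at low temperature when $d\ge3$ (Fröhlich et al., 1976). The first statement extends to all recurrent graphs (Cassi, 1992; Merkl and Wagner, 1994). The known proofs of the second rely on reflections, duality or explicit families of paths, which a general graph does not provide. To the best of our knowledge, it has remained open whether dimension greater than two suffices.

Effective resistance also plays a role in statistics. Building on Fan and Guan (2018), Yu et al. (2022) extended change point localisation from chains and lattices to arbitrary graphs. Their idea is to let effective resistance replace lattice geometry: the fluctuation carried by a set of nodes is charged to an electrical measure of its boundary. We likewise state our hypothesis in electrical terms, using the resistance from a set to infinity in place of their edge resistances. None of their theorems is needed. Our contributions are as follows.

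- We prove spontaneous magnetisation on every graph in which the resistance of a set decays polynomially in its volume (Theorem 3). This settles the problem for both the spectral and the isoperimetric dimension (Corollary 9).
- We show that the effective resistance determines the magnetisation of each node at low temperature, with the exact leading constant (Theorem 4).
- We show that transience on average, which has been proposed as a sufficient condition, is not one (Proposition 2).

### 1.1 Problem Setup

**Assumption 1** (Model). Let $G=(V,E)$ be a countably infinite connected graph without loops, with edge weights $w:E\to(0,\infty)$ such that $\mu(x)=\sum_yw(x,y)<\infty$ for all $x$. For a finite $\Lambda\subset V$ and $\beta,h\ge0$, the angles $\theta\in(\mathbb R/2\pi\mathbb Z)^\Lambda$ have density proportional to $e^{U(\theta)}$, where
$$U(\theta)=\beta\sum_{\{x,y\}\in E:\ \{x,y\}\cap\Lambda\ne\emptyset}w(x,y)\cos(\theta_x-\theta_y)+h\sum_{x\in\Lambda}\mu(x)\cos\theta_x$$
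and $\theta_x=0$ for $x\notin\Lambda$.

We write $\langle\cdot\rangle$ for the expectation and $m^\Lambda_x(\beta,h)=\langle\cos\theta_x\rangle$. By the inequalities of Ginibre (1970), this quantity is non-negative, non-decreasing in $\beta$ and $h$, and non-increasing in $\Lambda$. Let
$$m_x(\beta,h)=\lim_{\Lambda\uparrow V}m^\Lambda_x(\beta,h),\qquad m_x(\beta)=m_x(\beta,0).$$
We say that $G$ *orders* if $m_x(\beta)>0$ for some $x$ and some finite $\beta$. Our goal is a geometric condition that guarantees this.

### 1.2 Notation

For $g:V\to\mathbb R$, let $\mathcal E(g)=\sum_{\{x,y\}\in E}w(x,y)\{g(x)-g(y)\}^2$. For a finite non-empty $A\subset V$, let $\mu(A)=\sum_{x\in A}\mu(x)$. The effective resistance $R(A)\in(0,\infty]$ from $A$ to infinity is defined by
$$1/R(A)=\inf\{\mathcal E(g):\ g\text{ finitely supported},\ g=1\text{ on }A\},\tag{1}$$
and $R(x)=R(\{x\})$. The graph is recurrent if and only if $R(x)=\infty$.

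When $\Lambda,\beta,h$ are fixed, we write $m_x=m_x^\Lambda(\beta,h)$ and $\underline m=\min_{x\in\Lambda}m_x$. We also fix a target node $z\in\Lambda$. For a finitely supported $a\in\mathbb Z^V$, let
$$f(a)=\langle\cos(a\cdot\theta)\rangle,\qquad q(a)=\mathrm{Cov}\{\cos(a\cdot\theta),\cos\theta_z\}.$$
With $\delta_x$ the unit vector at $x$, the longitudinal and transverse correlations are
$$L(x)=q(\delta_x),\qquad T(x,y)=\langle\sin\theta_x\sin\theta_y\rangle,\qquad T(x)=T(x,z).$$
For $x\notin\Lambda$ we have $m_x=1$ and $L(x)=T(x)=0$. Differentiation gives
$$\partial_hm_z=\sum_x\mu(x)L(x),\qquad \partial_\beta m_z=\sum_{\{u,v\}\in E}w(u,v)\,q(\delta_u-\delta_v).\tag{2}$$

## 2 OBSTRUCTIONS TO ORDER

We begin with what is impossible. The first result is the classical Mermin–Wagner argument in resistance form. It serves as the benchmark for Theorem 4.

**Proposition 1.** *Under Assumption 1, $m_x(\beta)\le\{1+R(x)/\beta\}^{-1/2}$ for all $x\in V$ and $\beta>0$. In particular, a recurrent graph does not order.*

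Transience alone is not sufficient, as is known from trees (Pemantle and Steif, 1999). Bounded resistance at a positive proportion of the nodes is not sufficient either.

**Proposition 2.** *There is a graph with unit weights, degrees at most six and a node $o$ such that the following hold.*

*(i) For some constants $c,C>0$ and all large $n$, the ball of radius $n$ around $o$ has at most $Cn^3$ nodes, of which at least $cn^3$ satisfy $R(x)\le C$.*

*(ii) For every $\beta$, $\lim_{h\downarrow0}\sup_xm_x(\beta,h)=0$.*

### 2.1 Connections with Other Literature

On $\mathbb Z^d$ with $d\ge3$, proofs that avoid reflection positivity were given by Fröhlich and Spencer (1982), Kennedy and King (1986) and Garban and Spencer (2022). Order is also known in some random Euclidean environments (Dario and Garban, 2025; Disertori and Mihailescu, 2026). OpenAI (2026) recently obtained it for the quantum Heisenberg ferromagnet on $\mathbb Z^d$. All of these settings have a Euclidean structure.

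For general graphs, Burioni et al. (1999) stated that the $O(n)$ models are magnetised, in the limit $h\downarrow0$, whenever the return probability of the random walk is less than one on average over the starting node. This statement cannot hold in that generality. The walk from $x$ escapes with probability $1/\{\mu(x)R(x)\}$, so the graph in Proposition 2 satisfies their condition, and yet it is not magnetised.

For percolation, and hence for the Ising model, the corresponding question was asked by Benjamini and Schramm (1996), and the critical dimension is one. Duminil-Copin et al. (2020) answered it under the heat kernel bound $p_n(x,x)\le Cn^{-d/2}$ with $d>4$. Easo et al. (2025) treated all uniformly transient graphs. Isoperimetric dimension $d>1$ is now known to suffice; see Hartarsky et al. (2026) and the work credited there. These results do not transfer to continuous spins, as $\mathbb Z^2$ illustrates. Duminil-Copin et al. (2020) list an extension of their approach to the spin $O(n)$ models as an open problem. For $n=2$ we obtain the phase transition under their heat kernel hypothesis for every $d>2$, by a different method.

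## 3 SPONTANEOUS MAGNETISATION

**Assumption 2** (Resistance decay). There exist $\gamma\in(0,1)$ and $C_R>0$ such that $R(A)\le C_R\,\mu(A)^{-\gamma}$ for every finite non-empty $A\subset V$. We set $R_*=C_R^{1/(1-\gamma)}$.

**Theorem 3.** *Under Assumptions 1 and 2, there is a constant $C_1$, depending only on $\gamma$, such that*
$$m_x(\beta)\ge1/2\qquad\text{for all }x\in V\text{ and }\beta\ge C_1R_*.$$

**Theorem 4.** *Under Assumptions 1 and 2, there is a constant $C_2$, depending only on $\gamma$, such that for all $x\in V$ and $\beta\ge C_2R_*$,*
$$\left|\frac{1-m_x(\beta)}{R(x)/(2\beta)}-1\right|\le C_2\,\frac{\log(\beta/R_*)}{\beta/R_*}.$$

The bound of Proposition 1 is thus attained to leading order at every node. On $\mathbb Z^d$, this leading term is the first term of the expansion of Bricmont et al. (1981), which relies on infrared bounds.

**Remark 1** (Normalisation). Replacing $(w,\beta)$ by $(R_*w,\beta/R_*)$ changes neither the zero-field model nor $R(x)/\beta$, and it turns $C_R$ into $1$. It therefore suffices to treat $C_R=1$. In that case, taking $g=\mathbf 1_{\{x\}}$ in (1) gives $1/\mu(x)\le R(x)\le\mu(x)^{-\gamma}$, so that $\mu(x)\ge1$ and $R(x)\le1$.

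### 3.1 Correlation Inequalities

The two lemmas below hold under Assumption 1 for all $\Lambda$, $\beta$, $h$ and $z$. The first is the Cauchy–Schwarz inequality in the duplicated system of Ginibre (1970). Regev and Stephens-Davidowitz (2017) use a similar device for lattice Gaussians.

**Lemma 5.** *For all finitely supported $a,b\in\mathbb Z^V$ and all $u,v\in V$, we have $q(a)\ge0$ and*
$$\{f(b)q(a)-f(a)q(b)\}^2\le q(a-b)\,q(a+b),\tag{3}$$
$$\{m_vf(\delta_u-\delta_z)-m_uf(\delta_v-\delta_z)\}^2\le2\,q(\delta_u-\delta_v).\tag{4}$$

The second follows from the Lee–Yang theorem and standard facts about stable polynomials (see Brändén, 2007). The relations in (5) are classical; the last comes from a Ward identity (e.g. Aizenman and Simon, 1980).

**Lemma 6.** *For all $x,y\in V$,*
$$f(\delta_x-\delta_y)\ge m_xm_y,\qquad T(x,y)\ge0,\qquad h\sum_u\mu(u)T(u,y)\le1,\tag{5}$$
$$|q(\delta_x-\delta_y)-m_yL(x)-m_xL(y)|\le6\sqrt{T(x,y)T(x)T(y)}.\tag{6}$$
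*Moreover, if $\|a\|_1=k\ge1$, then*
$$q(a)\le(2k)^k\max\{T(x):a_x\ne0\}.\tag{7}$$

### 3.2 Removing the Magnetic Field

Inequality (4) is a nonlinear version of the formula for the derivative of an effective resistance with respect to an edge weight. It shows that weak order everywhere becomes strong order as $\beta$ grows.

**Proposition 7.** *Under Assumption 1, with $\Lambda$ and $h$ fixed,*
$$\frac1{1-m_z(\beta)}\ge\frac2{R(z)}\int_0^\beta\underline m(t)^4\,dt.$$

A small field supplies the weak order, so the difficulty is to remove the field. The next result shows that this costs only a bounded increase of $\beta$. Trading one parameter against another in this way follows Aizenman and Grimmett (1991) and Duminil-Copin et al. (2020).

**Proposition 8.** *Let Assumptions 1 and 2 hold with $C_R=1$. There is a constant $C_3$, depending only on $\gamma$, such that whenever $0<h\le1$ and $\underline m\ge1/2$,*
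$$h\,\partial_hm_z\le C_3\,h^{\gamma/4}(1+\partial_\beta m_z).$$

We outline the argument. By (2) and (5), the nodes with $L(x)<\varepsilon T(x)$ contribute at most $\varepsilon$ to $h\,\partial_hm_z$. To handle the other nodes, we give each edge a length that reflects its influence on $m_z$. By (6), a small ball in this metric contains a volume of at most $O(h^{-1}\varepsilon^{-2})$ of such nodes. Algorithm 1 then extracts separated clusters of at most this volume. Each cluster is paid for by the influence of the edges around it, at a rate given by its effective resistance.

> **Algorithm 1.** Ball growing (Awerbuch, 1985).
>
> **INPUT:** a finite set $Y\subset V$, a pseudo-metric with closed balls $B(\cdot,\cdot)$, and $r>0$.
>
> Set $Y'\leftarrow Y$ and $\mathcal A\leftarrow\emptyset$. While $Y'\ne\emptyset$:
>
> 1. Pick $y\in Y'$.
> 2. Find the least integer $k\ge0$ with $\mu(Y'\cap B(y,(k+1)r))\le2\mu(Y'\cap B(y,kr))$.
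> 3. Add $Y'\cap B(y,kr)$ to $\mathcal A$, and set $Y'\leftarrow Y'\setminus B(y,(k+1)r)$.
>
> **OUTPUT:** $\mathcal A$.

### 3.3 Comparisons with Garban and Spencer (2022)

Among earlier methods, that of Garban and Spencer (2022), which builds on Abbe et al. (2018), depends least on the lattice.

(a) *Assumptions.* It needs a random path whose intersections with an independent copy have exponential tails (Benjamini et al., 1998). We know of no construction of such paths from a heat kernel or isoperimetric bound alone.

(b) *Rates.* It gives $1-m_x=O(\sqrt{\beta^{-1}\log\beta})$ on $\mathbb Z^d$. Theorem 4 gives the exact leading term on every graph satisfying Assumption 2.

(c) *Scope.* It also covers non-abelian models with Nishimori disorder. Our argument is specific to the XY ferromagnet.

## 4 EXAMPLES

In this section, $G$ is locally finite with unit weights, and $p_n$ is the transition probability of its simple random walk.

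**Corollary 9.** *Theorems 3 and 4 apply, with $\gamma=1-2/d$, if either of the following holds for some $d>2$.*

**Case 1.** *There is $C$ such that $p_n(x,x)\le C\mu(x)n^{-d/2}$ for all $x$ and $n\ge1$.*

**Case 2.** *There is $c>0$ such that at least $c\,\mu(A)^{1-1/d}$ edges leave each finite set $A$.*

By Varopoulos (1985), Case 2 implies Case 1, and Case 1 implies the Sobolev inequality
$$\Big\{\sum_x\mu(x)|g(x)|^{2d/(d-2)}\Big\}^{1-2/d}\le C'\mathcal E(g)$$
for finitely supported $g$; see also Woess (2000, Section 14). Taking $g=1$ on $A$ gives Assumption 2, which proves the corollary. Both cases hold on $\mathbb Z^2$ with $d=2$, so the threshold cannot be lowered.

Together with Proposition 1, this gives exact criteria in several classes. A bounded degree graph with $p_{2n}(x,x)\asymp n^{-d/2}$ uniformly in $x$ orders if and only if $d>2$. This covers the graphical Sierpiński carpets (Barlow and Bass, 1999). A transient quasi-transitive graph satisfies Case 2 with $d=3$ (Woess, 2000, Section 5), so it orders as well.

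## 5 CONCLUSION

We have shown that the XY model orders on every graph of dimension greater than two, and that effective resistance governs its magnetisation at low temperature. Two questions remain open. We do not know whether $\sup_xR(x)<\infty$, the endpoint $\gamma=0$ of Assumption 2, is sufficient. We also have no result for the $O(n)$ models with $n\ge3$, for which we lack an analogue of Lemma 5.

## A PROOFS OF RESULTS IN SECTION 2

For a vector field $X=\sum_{u\in\Lambda}g(u)\,\partial/\partial\theta_u$ with constant coefficients, integration by parts gives
$$\langle XF\rangle=-\langle F\,XU\rangle.\tag{8}$$

*Proof of Proposition 1.* Let $h=0$, and let $g$ be supported in $\Lambda$ with $g(x)=1$. Applying (8) to $F=\sin\theta_x$ and to $F=XU$ gives
$$m_x=-\langle\sin\theta_x\,XU\rangle,\qquad\langle(XU)^2\rangle=-\langle X^2U\rangle\le\beta\mathcal E(g).$$
Since $\langle\sin^2\theta_x\rangle\le1-m_x^2$, the Cauchy–Schwarz inequality yields $m_x^2\le(1-m_x^2)\beta\mathcal E(g)$. Let $\Lambda\uparrow V$ and take the infimum over $g$. ∎

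*Proof of Proposition 2.*

**Constructing the graph.** For an integer $n\ne0$, let $2^{\nu(n)}$ be the largest power of two dividing $n$. Set $\nu(0)=0$ and $\ell(n)=1+\nu(n)^2$. Along each edge $e$ of $\mathbb Z^3$, one coordinate changes from some $n$ to $n+1$. Replace $e$ by a path of $\ell(e)=\ell(n)$ edges.

**Bounding the resistances.** For $N\ge1$ and $t\in\mathbb Z$,
$$\frac1{2N+1}\sum_{|n-t|\le N}\ell(n)\le\sum_{0\le j\le\log_2(|t|+N)}(1+j^2)(2^{-j}+N^{-1})\le C\log^3(2+|t|).\tag{9}$$
Taking $t=0$ shows that the ball of radius $n$ around the origin has $O(n^3)$ nodes and contains the lattice points of a cube of side proportional to $n$.

On $\mathbb Z^3$ there is a unit flow $I$ from the origin to infinity with $|I(e)|\le C(1+|e|)^{-2}$, where $|e|$ is the distance to the origin. For a lattice point $x$, Thomson's principle gives $R(x)\le\sum_eI(e)^2\ell(e+x)$. Both facts are in Lyons and Peres (2016, Chapter 2). By (9), the average of $R(x)$ over $x\in\{-N,\ldots,N\}^3$ is at most
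$$C\sum_e(1+|e|)^{-4}\log^3(2+|e|)<\infty.$$
Markov's inequality proves (i).

**Bounding the magnetisation.** Given $\theta$, independently open each edge $\{u,v\}$ and mark each node $u\in\Lambda$, with respective probabilities
$$1-e^{-\beta\{1+\cos(\theta_u-\theta_v)\}}\le p:=1-e^{-2\beta},\qquad1-e^{-h\mu(u)(1+\cos\theta_u)}\le12h.$$
Given the open edges and the marks, the density of $\theta$ is a product of factors over open edges and marked nodes only. It is therefore invariant under rotation of an unmarked open cluster contained in $\Lambda$. Hence $m_x^\Lambda$ is at most the probability that the cluster of $x$ is marked or leaves $\Lambda$.

Fix $k\ge1$. Cut each path corresponding to some $n\in2^k\mathbb Z\setminus\{0\}$ into segments of between $k^2$ and $2k^2$ edges. Delete the edges and interior nodes of these segments, and call the remaining components cells. A cell is either a single node or a subdivided box with at most $2^{k+1}$ lattice points per side, so at most $24\cdot4^k$ segments are attached to it.

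Each $x$ lies in a cell or in a segment between two cells. These one or two cells, together with their attached segments, contain at most $N_k$ nodes, where $N_k$ depends only on $k$. The cluster of $x$ stays in this set unless one of the attached segments is entirely open. Taking $\Lambda$ large gives
$$m_x(\beta,h)\le48\cdot4^kp^{k^2}+12hN_k.$$
Letting $h\downarrow0$ and then $k\to\infty$ proves (ii). ∎

## B PROOFS OF RESULTS IN SECTION 3

Let $H_u=h\mu(u)+\beta\sum_{v\notin\Lambda}w(u,v)$. Then
$$U=U_0+\sum_{u\in\Lambda}H_u\cos\theta_u,\qquad U_0=\beta\sum_{\{u,v\}\in E,\ u,v\in\Lambda}w(u,v)\cos(\theta_u-\theta_v).$$
The law of $\theta$ is invariant under $\theta\mapsto-\theta$, so odd functions have mean zero.

*Proof of Lemma 5.* Let $(\alpha,\phi)$ have density proportional to $e^{U(\alpha+\phi)+U(\alpha-\phi)}$, with $\alpha=\phi=0$ outside $\Lambda$. The map $(\alpha,\phi)\mapsto(\alpha+\phi,\alpha-\phi)$ is a surjective endomorphism of a torus, so it preserves Haar measure. Hence $\theta=\alpha+\phi$ and $\theta'=\alpha-\phi$ are independent samples of the model.

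Write $U(\theta)=\sum_jJ_j\cos(b_j\cdot\theta)$ with all $J_j\ge0$. Then
$$e^{U(\alpha+\phi)+U(\alpha-\phi)}=\exp\Big\{2\sum_jJ_j\cos(b_j\cdot\alpha)\cos(b_j\cdot\phi)\Big\}.$$
Expanding the exponential gives a non-negative combination of terms $\psi(\alpha)\psi(\phi)$ with $\psi$ real. Therefore $[F,F']=\mathbb E\{F(\alpha)F'(\phi)\}$ is a symmetric positive semi-definite form on real continuous functions.

Let $F_a(\alpha)=\sin(a\cdot\alpha)\sin\alpha_z$. The product formula for sines gives
$$4F_{a+b}(\alpha)F_{a-b}(\phi)=\{\cos(a\cdot\theta+b\cdot\theta')-\cos(a\cdot\theta'+b\cdot\theta)\}(\cos\theta_z-\cos\theta'_z).$$
Taking expectations,
$$2[F_{a+b},F_{a-b}]=f(b)q(a)-f(a)q(b).$$
With $b=0$ this reads $q(a)=2[F_a,F_a]\ge0$. The Cauchy–Schwarz inequality now gives (3).

Let $K_a(\alpha)=\cos(a\cdot\alpha)$. The product formula for cosines gives $[K_{a+b},K_{a-b}]=f(a)f(b)$. Since $2F_{\delta_u-\delta_v}=K_{\delta_u-\delta_v-\delta_z}-K_{\delta_u-\delta_v+\delta_z}$, we obtain
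$$2[K_{\delta_u+\delta_v-\delta_z},F_{\delta_u-\delta_v}]=m_vf(\delta_u-\delta_z)-m_uf(\delta_v-\delta_z).$$
As $[K_a,K_a]\le1$, the Cauchy–Schwarz inequality gives (4). ∎

*Proof of Lemma 6.* Let $\sigma_x=e^{i\theta_x}$, and let $\mathbb H$ be the open upper half-plane. We use the Lee–Yang theorem for plane rotators (Dunlop, 1979; Lieb and Sokal, 1981, Section 4). It states that
$$Z(\eta,\eta')=\int\exp\Big\{U_0(\theta)+\sum_{x\in\Lambda}(\eta_x\sigma_x+\eta'_x\bar\sigma_x)\Big\}\,d\theta\ne0$$
whenever all $\eta_x$ and $\eta'_x$ have positive real part. For a field written as $h^1_x\cos\theta_x+h^2_x\sin\theta_x$, this is the condition $\mathrm{Re}\,h^1_x>|\mathrm{Im}\,h^2_x|$.

Call $\sigma_x$ and $-\bar\sigma_x$ the two *variables at $x$*. All joint moments of these variables are real. Covariances below are bilinear, with no complex conjugation.

**Step 1.** We claim that, for any variables $\xi_1,\ldots,\xi_k$, with repetitions allowed,
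$$\Big\langle\prod_{j=1}^k(s_j+\xi_j)\Big\rangle\ne0\qquad\text{for all }s\in\mathbb H^k.\tag{10}$$
Variables at nodes outside $\Lambda$ equal $\pm1$ and can be discarded.

Let $\mathcal F$ be the class of entire functions on $\mathbb C^{2|\Lambda|}$ with two properties. They have no zero in $\mathbb H^{2|\Lambda|}$. In each coordinate $t$ they are bounded by $C\exp(C|t|^{1/2})$, with $C$ locally uniform in the other coordinates.

The function $F_0(\zeta,\zeta')=Z(\zeta,-\zeta')$ belongs to $\mathcal F$. Rotating all angles by $\pi/2$ shows that it equals $Z(-i\zeta,-i\zeta')$, which gives the first property. The second follows by integrating over $\theta_x$ first, because
$$\Big|\frac1{2\pi}\int e^{s\sigma_x+s'\bar\sigma_x}d\theta_x\Big|=\Big|\sum_{n\ge0}\frac{(ss')^n}{(n!)^2}\Big|\le e^{2\sqrt{|ss'|}}.$$

Let $F\in\mathcal F$, and fix all coordinates but $t$ in $\mathbb H$. Hadamard's factorisation for functions of order less than one gives $\partial_tF/F=\sum_l(t-t_l)^{-1}$, where the zeros $t_l$ lie outside $\mathbb H$. This sum has non-positive imaginary part for $t\in\mathbb H$. Hence $(s+\partial_t)F\in\mathcal F$ whenever $\mathrm{Im}\,s<0$, the growth bound being preserved by Cauchy's estimates.

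Each $\xi_j$ is inserted in the integral defining $F_0$ by a partial derivative $\partial_j$. Thus $\prod_j(s_j+\partial_j)F_0$ has no zero in $\mathbb H^{2|\Lambda|}$ when all $\mathrm{Im}\,s_j<0$. Let $(\zeta,\zeta')\to(H/2,-H/2)$ from within $\mathbb H^{2|\Lambda|}$. The limit is a positive multiple of the polynomial in (10), which is not identically zero. By Hurwitz's theorem it has no zero with all $\mathrm{Im}\,s_j<0$. Its coefficients are real, so (10) follows.

Real shifts preserve $\mathbb H$, so (10) remains true if any $\xi_j$ is replaced by $\tilde\xi_j=\xi_j-\langle\xi_j\rangle$.

**Step 2.** By (10), the real polynomial $\langle(t+\tilde\xi_1)(t+\tilde\xi_2)\rangle=t^2+\mathrm{Cov}(\xi_1,\xi_2)$ has only real zeros. Hence $\mathrm{Cov}(\xi_1,\xi_2)\le0$, that is,
$$f(\delta_x+\delta_y)\le m_xm_y\le f(\delta_x-\delta_y).$$
Since $2T(x,y)=f(\delta_x-\delta_y)-f(\delta_x+\delta_y)$, either variable $\xi$ at $x$ satisfies
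$$|\mathrm{Cov}(\xi,\sigma_y)|+|\mathrm{Cov}(\xi,\bar\sigma_y)|=2T(x,y).\tag{11}$$
In particular $T\ge0$. For $y\in\Lambda$, applying (8) with $g=\mathbf 1_\Lambda$ and $F=\sin\theta_y$ gives $\sum_{u\in\Lambda}H_uT(u,y)=m_y\le1$. This proves (5).

**Step 3.** Take three variables and $\tau>0$. Let $\kappa=\langle\tilde\xi_1\tilde\xi_2\tilde\xi_3\rangle$ and $v_1=|\mathrm{Cov}(\xi_2,\xi_3)|+\tau$, and define $v_2,v_3$ cyclically. Then
$$\Big\langle\prod_{j=1}^3(t/v_j+\tilde\xi_j)\Big\rangle=\frac{t^3}{v_1v_2v_3}-ct+\kappa,\qquad c=\sum_{j=1}^3\frac{v_j-\tau}{v_j}\in[0,3].$$
By (10) this cubic has only real zeros, so its discriminant is non-negative. This means $27\kappa^2\le4c^3v_1v_2v_3$, and hence $\kappa^2\le4v_1v_2v_3$.

Let $\tau\downarrow0$. For variables at $x,y,z$, (11) gives $\kappa^2\le32\,T(x,y)T(x)T(y)$. Finally,
$$q(\delta_x-\delta_y)-m_yL(x)-m_xL(y)=\langle(\sigma_x-m_x)(\bar\sigma_y-m_y)(\cos\theta_z-m_z)\rangle.$$
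Since $\cos\theta_z=(\sigma_z+\bar\sigma_z)/2$ and $\sqrt{32}<6$, we obtain (6).

**Step 4.** Write $e^{ia\cdot\theta}=\pm\xi_1\cdots\xi_k$, and let $\xi_0$ be a variable at $z$. Define the real polynomials
$$\Pi(t)=\Big\langle\prod_{j=1}^k(t+\xi_j)\Big\rangle,\qquad\Pi_0(t)=\Big\langle\tilde\xi_0\prod_{j=1}^k(t+\xi_j)\Big\rangle.$$
The polynomial $\Pi$ is monic, and by (10) its zeros $t_1,\ldots,t_k$ are real. They satisfy $|t_l|\le2k$, because $|\Pi(t)/t^k-1|\le e^{1/2}-1<1$ for $|t|\ge2k$. The polynomial $\Pi_0$ has degree at most $k-1$, and its coefficient of $t^{k-1}$ is $\sum_j\mathrm{Cov}(\xi_0,\xi_j)$.

By (10), $s\Pi(t)+\Pi_0(t)\ne0$ for $s,t\in\mathbb H$. So $-\Pi_0/\Pi$ has non-positive imaginary part on $\mathbb H$, which forces its poles to be simple with positive residues. It also vanishes at infinity. Therefore
$$-\frac{\Pi_0(t)}{\Pi(t)}=\sum_{l=1}^k\frac{c_l}{t-t_l},\qquad c_l\ge0,\qquad\sum_lc_l=\sum_{j=1}^k|\mathrm{Cov}(\xi_0,\xi_j)|.$$
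Multiplying by $\Pi(t)$ and setting $t=0$ gives
$$|\mathrm{Cov}(\xi_0,\xi_1\cdots\xi_k)|\le(2k)^{k-1}\sum_{j=1}^k|\mathrm{Cov}(\xi_0,\xi_j)|.$$
Average over the two choices of $\xi_0$ and use (11). This yields $q(a)\le(2k)^{k-1}\sum_x|a_x|T(x)$, which implies (7). ∎

*Proof of Proposition 7.* We have $m_z<1$, since $z\in\Lambda$. Suppose first that $\underline m>0$, and let
$$g(x)=f(\delta_x-\delta_z)/m_x-m_z.$$
Then $g$ vanishes outside $\Lambda$, and $g(z)=1/m_z-m_z\ge2(1-m_z)$. By (1), (4) and (2),
$$\frac{4(1-m_z)^2}{R(z)}\le\mathcal E(g)\le\frac2{\underline m^4}\sum_{\{u,v\}\in E}w(u,v)q(\delta_u-\delta_v)=\frac{2\,\partial_\beta m_z}{\underline m^4}.$$
Hence $\partial_\beta(1-m_z)^{-1}\ge2\underline m^4/R(z)$. This also holds when $\underline m=0$, by monotonicity. Integrating over $\beta$ completes the proof. ∎

*Proof of Proposition 8.* Throughout, $C$ denotes constants that depend only on $\gamma$.

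**Step 1.** We show that there is $M=Ch^{-\gamma/8}\ge1$ such that, for every finite non-empty $S\subset V$ and every $a$ supported in $S$ with $\|a\|_1\le4$,
$$q(a)\le M\max_{x\in S}\{L(x)+hT(x)\}.\tag{12}$$

Let $Q_k$ be the maximum of $q(a)$ over all $a$ supported in $S$ with $\|a\|_1\le k$. This sequence is non-decreasing, and $Q_1=\max_SL$. Let $k\ge2$ and $0<\|a\|_1\le k$. Choose $x$ with $a_x\ne0$ and put $b=\mathrm{sign}(a_x)\delta_x$. Since $f(b)\ge1/2$ and $f(a)\le1$, (3) gives
$$q(a)/2\le Q_1+\sqrt{Q_{k-1}Q_{k+1}}\le2\sqrt{Q_{k-1}Q_{k+1}}.$$
Hence $Q_k^2\le16\,Q_{k-1}Q_{k+1}$ for all $k\ge2$.

If $Q_1=0$, then every $Q_k$ vanishes. Otherwise $\log(4^{k^2}Q_k)$ is convex in $k\ge1$. With $n=\lceil8/\gamma\rceil$, convexity and (7) give
$$Q_4\le C\,Q_1^{1-1/n}Q_{3n+1}^{1/n}\le Ch^{-1/n}\big(\max_SL\big)^{1-1/n}\big(\max_ShT\big)^{1/n}.$$
This proves (12).

**Step 2.** Give each edge the length
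$$\lambda(u,v)=\big\{Mq(\delta_u-\delta_v)+hT(u)+hT(v)\big\}^{1/2},$$
and let $\mathrm{dist}$ be the resulting path pseudo-metric on $V$. By (2) and (5),
$$\sum_{\{u,v\}\in E}w(u,v)\lambda(u,v)^2\le M\,\partial_\beta m_z+1.\tag{13}$$
We claim that if $L(y)=s>0$ and $\mathrm{dist}(x,y)<\sqrt s/128$, then
$$s/4\le L(x)\le4s\qquad\text{and}\qquad q(\delta_x-\delta_y)\le s/4.\tag{14}$$

This is trivial for $x=y$. Otherwise, take a path from $y$ to $x$ of length less than $\sqrt s/128$. Let $s_*\ge s$ be the maximum of $L+hT$ over its nodes. Each of these nodes is an endpoint of an edge of the path, so it satisfies $hT\le s$.

For consecutive nodes $u,v$, apply (3) with $a=\delta_u$ and $b=\delta_v$, and then (12):
$$\Big|\frac{L(u)}{m_u}-\frac{L(v)}{m_v}\Big|\le4\sqrt{q(\delta_u-\delta_v)\,Ms_*}\le4\lambda(u,v)\sqrt{s_*}.$$
Thus, along the path, $L/m$ stays within $\sqrt{ss_*}/32$ of its value $L(y)/m_y\in[s,2s]$. It follows that $s_*\le3s+s_*/32$, so $s_*\le4s$. Consequently $L(x)/m_x\in[15s/16,33s/16]$, which gives the first part of (14).

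Next apply (3) with $a=\delta_u-\delta_y$ and $b=\delta_v-\delta_y$. By (5), $f(a)$ and $f(b)$ are at least $1/4$. The vector $a+b$ is supported on the path and has norm at most four. Hence (12) gives
$$\Big|\frac{q(\delta_u-\delta_y)}{f(\delta_u-\delta_y)}-\frac{q(\delta_v-\delta_y)}{f(\delta_v-\delta_y)}\Big|\le16\lambda(u,v)\sqrt{s_*}\le32\lambda(u,v)\sqrt s.$$
The ratio vanishes at $y$. Summing along the path and using $f\le1$ gives the second part of (14).

**Step 3.** Put $\varepsilon=h^{\gamma/4}$ and $N=48^2/(h\varepsilon^2)$. For integers $j\ge0$, let
$$Y_j=\{x\in\Lambda:\ L(x)\ge\varepsilon T(x),\ \ 4^{-j-1}<L(x)\le4^{-j}\},\qquad\rho_j=2^{-j-8}.$$
Since $0\le L\le1$, every node outside $\bigcup_jY_j$ satisfies $L\le\varepsilon T$. By (2) and (5),
$$h\,\partial_hm_z\le\varepsilon+h\sum_j4^{-j}\mu(Y_j).\tag{15}$$

Let $x,y\in Y_j$ with $\mathrm{dist}(x,y)\le\rho_j$, and put $s=L(y)$. Then $\rho_j<\sqrt s/128$, so (14) applies, and $T(x)T(y)\le4s^2/\varepsilon^2$. By (14) and (6),
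$$\frac s4\ge q(\delta_x-\delta_y)\ge\frac s2-\frac{12s}\varepsilon\sqrt{T(x,y)}.$$
Hence $T(x,y)\ge(\varepsilon/48)^2$. The last inequality in (5) now yields
$$\mu(Y_j\cap B(y,\rho_j))\le N\qquad\text{for all }y\in Y_j.\tag{16}$$

**Step 4.** Let $P=\lceil\log_2N\rceil$ and $r_j=\rho_j/P$. Let $\mathcal A_j$ be the output of Algorithm 1 with input $(Y_j,\mathrm{dist},r_j)$.

The algorithm always finds $k\le P-1$. Otherwise $\mu(Y'\cap B(y,\rho_j))>2^P\mu(y)\ge N$, using $\mu(y)\ge1$ from Remark 1, and this contradicts (16). It follows that:

- each $A\in\mathcal A_j$ satisfies $\mu(A)\le N$;
- distinct members of $\mathcal A_j$ are at distance greater than $r_j$;
- $\sum_{A\in\mathcal A_j}\mu(A)\ge\mu(Y_j)/2$.

For $A\in\mathcal A_j$, define
$$g_A(x)=\max\{r_j/2-\mathrm{dist}(x,A),\,0\}.$$
For fixed $j$, these functions have disjoint supports. If $g_A(x)>0$, then (14) gives $4^{-j-2}<L(x)\le4^{-j+1}$. Thus $g_A$ is supported in the finite set $\Lambda$. Moreover, each node lies in at most three supports over all $j$, so each edge meets at most six. Since $|g_A(u)-g_A(v)|\le\lambda(u,v)$, (13) gives
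$$\sum_j\sum_{A\in\mathcal A_j}\mathcal E(g_A)\le6(M\,\partial_\beta m_z+1).\tag{17}$$

**Step 5.** We now charge each cluster to its effective resistance. As $g_A=r_j/2$ on $A$, (1) and Assumption 2 imply
$$\mathcal E(g_A)\ge\frac{r_j^2}{4R(A)}\ge\frac{r_j^2}4\,\mu(A)^\gamma\ge2^{-18}P^{-2}N^{\gamma-1}4^{-j}\mu(A).$$
Summing over $A$ and $j$, and using (15) and (17), we obtain
$$h\,\partial_hm_z\le\varepsilon+6\cdot2^{19}P^2\,hN^{1-\gamma}(M\,\partial_\beta m_z+1).$$
Finally, $\varepsilon=h^{\gamma/4}$, $hN^{1-\gamma}\le48^2h^{\gamma/2}$, $P^2\le Ch^{-\gamma/8}$ and $1\le M\le Ch^{-\gamma/8}$. The claim follows. ∎

*Proof of Theorem 3.* By Remark 1, assume $C_R=1$. Fix $\Lambda$. Let $\Phi(h)=4C_3h^{\gamma/4}/\gamma$, and choose $h_0\in(0,1]$, depending only on $\gamma$, with $\Phi(h_0)\le1/8$.

**Step 1.** At $(\beta,h)=(0,h_0)$ the spins are independent, and each is in a field $h_0\mu(x)\ge h_0$. Hence $\underline m\ge c_0$ for some $c_0>0$ depending only on $h_0$. By monotonicity, this holds at $(\beta,h_0)$ for every $\beta$. Put $\beta_0=2/c_0^4$. Proposition 7 and $R(z)\le1$ give $\underline m\ge3/4$ at $(\beta_0,h_0)$.

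**Step 2.** For $h\in[0,h_0]$, let
$$\beta(h)=\beta_0+\Phi(h_0)-\Phi(h),\qquad\varphi_z(h)=m^\Lambda_z(\beta(h),h).$$
Let $h_1$ be the infimum of those $h\in[0,h_0]$ such that $\min_{z\in\Lambda}\varphi_z\ge1/2$ on $[h,h_0]$. On $(h_1,h_0]$, Proposition 8 gives, for every $z\in\Lambda$,
$$\varphi_z'(h)=\partial_hm_z-\Phi'(h)\,\partial_\beta m_z\le\Phi'(h).$$
Therefore $\varphi_z(h_1)\ge3/4-\Phi(h_0)\ge5/8$. Since $\Lambda$ is finite and each $\varphi_z$ is continuous, this forces $h_1=0$.

Thus $m_z^\Lambda(\beta,0)\ge5/8$ for all $z$ and all $\beta\ge C_1:=\beta_0+1$. The constant $C_1$ does not depend on $\Lambda$, so we may let $\Lambda\uparrow V$. ∎

*Proof of Theorem 4.* Again assume $C_R=1$, so that $R(x)\le1$. Proposition 1 and the inequality $(1+t)^{-1/2}\le1-t/2+3t^2/8$, valid for $t\ge0$, give
$$1-m_x(\beta)\ge\frac{R(x)}{2\beta}\Big(1-\frac3{4\beta}\Big).$$

For the upper bound, fix $\Lambda\ni x$ and $h=0$. By Theorem 3, $\underline m(t)\ge1/2$ for $t\ge C_1$. For $t\ge2C_1$, Proposition 7 then gives $1-\underline m(t)\le16/t$, and so $\underline m(t)^4\ge1-64/t$. Consequently,
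$$\int_0^\beta\underline m(t)^4\,dt\ge\beta-2C_1-64\log\beta\qquad\text{for }\beta\ge2C_1.$$
The right-hand side is at least $\beta/2$ once $\beta$ exceeds a constant depending only on $\gamma$. For such $\beta$, a second application of Proposition 7 yields
$$1-m_x^\Lambda(\beta,0)\le\frac{R(x)}{2\beta}\Big(1+\frac{4C_1+128\log\beta}\beta\Big).$$
Letting $\Lambda\uparrow V$ completes the proof. ∎
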